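\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\up}{\mathbf e_+}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]

\title[A many-body Landau--Zener--Dykhne formula]
{Exponentially small transitions in the thermodynamic limit: a Landau--Zener--Dykhne formula for the quantum Ising ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the transverse field Ising ferromagnet on $\Z^d$ when its longitudinal field is reversed at a small constant rate $v$. The thermodynamic limit is taken first, and the dimension and the coupling constants are arbitrary. We prove that the density of excitations left by the sweep is $\exp(-(2\gamma+o(1))/v)$, where $\gamma$ is the integral of the mass gap along the imaginary field axis, from the origin to the Yang--Lee edge. The magnetization remaining when the field passes through zero is $\exp(-(\gamma+o(1))/v)$. The rate $\gamma$ is positive in the whole disordered phase. Dykhne's formula for the exponent thus holds for an interacting, non-integrable system with infinitely many modes, the Yang--Lee edge playing the role of the complex crossing point. No small gap or Stokes line hypothesis is made.
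\end{abstract}

\maketitle

\section{Introduction}

When the parameters of a linear wave system vary slowly and analytically, its modes exchange only exponentially small amounts of energy. This happens for spins in slowly varying magnetic fields, for the electronic levels of molecules and for waves in inhomogeneous media. Following Landau and Zener, Dykhne \cite{Dy} found the exponent for two levels. If the Hamiltonian depends on $x=vt$, the transition probability behaves as
\begin{equation}\label{dykhne}
\exp\Big(-\frac2v\,\im\int_0^{x_c}(E_1-E_0)(x)\,dx\Big),\qquad v\to0,
\end{equation}
where $x_c$ is a complex point at which the two eigenvalues meet.

The mathematical theory of \eqref{dykhne} rests on the complex WKB method, see \cite{JKP,J97}. It was applied to Born--Oppenheimer wave packets by Hagedorn and Joye \cite{HJ}, and to general dispersive systems in $1+1$ dimensions by Joye and Marx \cite{JM}, whose paper is our starting point. The method needs dissipative domains, that is, regions of the complex plane in which one mode can be followed without being swamped by the others. Their existence is a global question which, as stressed in \cite{JM}, is hard to settle. It is obtained there for finitely many non-degenerate modes with avoided crossings of sufficiently small width.

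An extended quantum system is far from this situation. A lattice of $N$ spins has $2^N$ levels, which form continua as $N\to\infty$, and there is no reduction to two of them. Adiabatic theorems with errors uniform in $N$ are available for gapped systems \cite{BDF,HT}; they give upper bounds by powers of $v$. The many-body Landau--Zener problem has also been treated perturbatively for fast sweeps \cite{GS}. We know of no earlier determination of the exponential rate for a non-integrable lattice system in the thermodynamic limit.

The purpose of this paper is to determine this rate for the quantum Ising ferromagnet
\begin{equation}\label{ham}
H(h)=-J\sum_{\{x,x'\}}Z_xZ_{x'}-g\sum_xX_x-hS,\qquad S=\sum_xZ_x,
\end{equation}
driven according to
\begin{equation}\label{evol}
i\partial_t\psi(t)=H(-vt)\psi(t).
\end{equation}
Here $X_x,Y_x,Z_x$ are Pauli matrices and the first sum is over nearest neighbours. In the variable $vt$, \eqref{evol} is a first order system with small parameter $v$, of the kind analysed in \cite{JM}. For $J=0$ it consists of independent copies of the Landau--Zener problem.

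Let us describe the result informally; the precise statement is Theorem \ref{main}. All spins point up at $t=-\infty$, and an adiabatic evolution would reverse all of them. Let $n(v)$ be the density of spins which fail to reverse, in infinite volume. By the Lee--Yang theorem, the ground state energy density can be singular only for imaginary $h$. Its singularities $\pm iy_c$ nearest to the origin are the Yang--Lee edges. For $0\le y<y_c$, let $\Delta(y)$ be the mass gap in the field $h=iy$, defined as the decay rate of the two-point function in imaginary time. We prove that
\begin{equation}\label{formula}
\lim_{v\to0}\,v\log n(v)=-2\int_0^{y_c}\Delta(y)\,dy
\end{equation}
in every dimension and for all $g>0$, $J\ge0$. We also prove that the integral is positive in the whole disordered phase.

The proof replaces dissipative domains by an invariant cone. We show that for $\re t\le0$ the exact solution $\psi(t)$ has the Lee--Yang property: its generating polynomial has no zero in the unit polydisc. On the imaginary time axis, the transition probability then behaves like the transmission coefficient of a barrier, made of the times at which $|h|<y_c$. When the barrier is cut into slabs, their coefficients multiply, up to factors polynomial in $N$ and the cost of thin transition layers. Polynomial factors are harmless, because the thermodynamic limit is reached for $N$ polynomial in $1/v$. Finally, the coefficient of one slab is identified by means of correlation inequalities.

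Several tools come from earlier work. The closure properties of Lee--Yang polynomials and their use for quantum spins go back to \cite{As,SF}, see also \cite{Ru}. They were recently used to prove spectral gaps in real fields \cite{WBGL,RT,BGLW}. Complex invariant cones appear in \cite{Rugh}, and a different Wick rotation is applied to adiabatic problems in \cite{GLMP}. Lemma \ref{decomp} is a version, for two replicas with conjugate fields, of the backbone expansion of \cite{Ai}; it resembles the Christoffel--Darboux identity of \cite{HL}. The transfer of exponential decay by subharmonicity is due to \cite{PL}. For the classical Ising model, the counterparts of the equilibrium Lemma \ref{edge} are in \cite{JN,Ott}.

Section \ref{s:hyp} defines the quantities in \eqref{formula}. Section \ref{s:ly} develops the calculus of Lee--Yang vectors, and Section \ref{s:time} applies it to $\psi(t)$. The product estimates are in Section \ref{s:prod} and the main theorem in Section \ref{s:main}. The remaining proofs are collected in Section \ref{s:tech}.

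\section{Hypotheses and equilibrium quantities}\label{s:hyp}

We fix $d\ge1$, $g>0$ and $J\ge0$. The sites form the torus $\Lambda=(\Z/L\Z)^d$, with $L\ge3$, and $N=L^d$. Constants $c,C>0$ do not depend on $L$ or $v$ unless we say so.

\subsection{The scattering problem}
We write $(\cdot,\cdot)$ for the scalar product.

\begin{Le}\label{scatt}
Up to a phase, \eqref{evol} has a unique normalized solution such that $(\psi(t),Z_x\psi(t))\to1$ for all $x$ as $t\to-\infty$. The probability that all spins point down has a limit $P_L(v)$ as $t\to+\infty$. The quantities
\[
n_L(v)=\lim_{t\to+\infty}\big(\psi(t),\tfrac12(1+Z_0)\psi(t)\big),\qquad
M_L(v)=(\psi(0),Z_0\psi(0))
\]
are well defined. For $v$ small they have limits $n(v)$, $M(v)$ as $L\to\infty$, and
\begin{equation}\label{tl}
|n_L(v)-n(v)|+|M_L(v)-M(v)|\le e^{-cvL}\qquad\text{for }L\ge v^{-3}.
\end{equation}
\end{Le}

The proof is in Section \ref{p:scatt}. Translation invariance gives
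\begin{equation}\label{union}
n_L\le1-P_L\le Nn_L.
\end{equation}

\subsection{Facts from the theory of ferromagnets}
By Trotter's formula, the imaginary time evolution generated by \eqref{ham} is a limit of classical ferromagnetic Ising models on $\Lambda$ times a discretized interval. For real $h$ this yields a probability measure on paths $\sigma_x(\tau)=\pm1$, which satisfies the Griffiths, FKG and GHS inequalities. We also use the following results.

\begin{description}
\item[(LY)] The partition function of a finite classical Ising ferromagnet does not vanish if all fields have positive real part \cite{LY}.
\item[(A)] If two polynomials, of degree at most one in each variable, have no zero in the open unit polydisc, neither has their coefficientwise product \cite{As,Ru}.
\item[(U)] In a finite classical Ising ferromagnet in zero field, let $u_{2k}$ be the joint cumulant of $2k$ spins, not necessarily distinct. Then $(-1)^{k-1}u_{2k}$ is non-negative \cite{Sh}, and non-decreasing in each coupling \cite[Theorem 1]{CJN}.
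\item[(S)] There is $J_c=J_c(d,g)\in(0,\infty)$ such that the ground state has a spontaneous magnetization for $J>J_c$, while for $J<J_c$ the infinite volume two-point function of the path measure at $h=0$ decays exponentially in space and time \cite[Theorem 1.1]{BG}.
\end{description}

\subsection{The Yang--Lee edge}
For real $h$, set $e(h)=\lim_LN^{-1}\inf\operatorname{spec}H(h)$. We define $y_c$ as the supremum of the $y$ such that $e|_{(-y,y)}$ extends holomorphically to $|h|<y$. Thus $y_c=0$ if $e$ is not analytic at $0$.

The function $\operatorname{Tr}e^{-LH(h)}$ is even, entire and of exponential type. By (LY) and Hurwitz's theorem its zeros $i\xi_j$ are imaginary. Hence $m_L=(NL)^{-1}\partial_h\log\operatorname{Tr}e^{-LH(h)}$ satisfies
\begin{equation}\label{herg}
\re m_L(h)=\int\frac{\re h}{|h-i\xi|^2}\,d\mu_L(\xi),\qquad
\mu_L=\frac1{NL}\sum_j\delta_{\xi_j}.
\end{equation}
By convexity and Vitali's theorem, $m_L$ converges on $\re h>0$ to the continuation $m$ of $-e'$. The measures $\mu_L$ converge vaguely to an even measure $\mu$, which represents $m$ as in \eqref{herg}. We have $\mu\ne0$, because $m(h)\to1$ as $h\to+\infty$. The reflection principle gives
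\begin{equation}\label{supp}
y_c=\operatorname{dist}(0,\operatorname{supp}\mu)<\infty.
\end{equation}

\begin{Le}\label{edge}
\begin{enumerate}
\item If $y<y_c$, then $\operatorname{Tr}e^{-LH(h)}$ has no zero in $|h|\le y$ for $L$ large.
\item We have $y_c>0$ if $J<J_c$, and $y_c=0$ if $J>J_c$.
\end{enumerate}
\end{Le}

This is proved in Section \ref{p:edge}.

\subsection{The mass gap in an imaginary field}
For real $h$, let $\Omega$ be the normalized ground state of $H(h)$ and $E$ its energy. Set
\[
G_h(x,\ell)=\lim_{L\to\infty}\Big[(\Omega,Z_0e^{-\ell(H(h)-E)}Z_x\Omega)-(\Omega,Z_0\Omega)^2\Big].
\]

\begin{Pro}\label{gap}
This limit exists for large real $h$, and extends holomorphically to $\{\re h>0\}\cup\{|h|<y_c\}$. For $0\le y<y_c$ the limit
\begin{equation}\label{delta}
\Delta(y)=-\lim_{\ell\to\infty}\frac1\ell\log\sum_{x\in\Z^d}G_{iy}(x,\ell)
\end{equation}
exists. The function $\Delta$ is non-increasing, and $0<\Delta\le2g$.
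\end{Pro}

The proof is in Section \ref{p:gap}. We define
\begin{equation}\label{gamma}
\gamma=\int_0^{y_c}\Delta(y)\,dy.
\end{equation}

\section{Lee--Yang vectors}\label{s:ly}

\subsection{The cone}
We regard vectors as functions of $\sigma\in\{\pm1\}^\Lambda$. The two constant configurations are written $+$ and $-$. The indicator function of $+$ is $\up$, and $\one$ is the function equal to one. We use the \emph{bilinear} pairing and the antilinear involution
\[
\pa\varphi\psi=\sum_\sigma\varphi(\sigma)\psi(\sigma),\qquad
(\Theta\psi)(\sigma)=\overline{\psi(-\sigma)}.
\]
Let $\cC$ be the set of vectors whose polynomial $\sum_\sigma\psi(\sigma)\prod_{x:\sigma_x=-1}z_x$ has no zero in the open unit polydisc. It is invariant under each $Z_b$, and $\cC\cup\{0\}$ is closed by Hurwitz's theorem. Setting each variable equal to $z$ or to $0$ shows that $|\psi(\sigma)|\le|\psi(+)|$ for $\psi\in\cC$.

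Let $R_z$ be multiplication by $z^{\#\{x:\sigma_x=-1\}}$. Then $e^{\lambda S}$ is a multiple of $R_{e^{-2\lambda}}$, and $R_\rho\cC$ consists of the vectors without zeros in the open polydisc of radius $1/\rho$. We reserve the letter $R$ for
\[
R=e^{S/N}.
\]
The basic quantities are
\begin{gather*}
D(\varphi,\psi)=|\pa\varphi\psi|^2-|\pa{\Theta\varphi}\psi|^2,\qquad
p(\varphi,\psi)=\frac{D(\varphi,\psi)}{|\pa\varphi\psi|^2},\\
p(\psi)=p(\up,\psi)=1-\Big|\frac{\psi(-)}{\psi(+)}\Big|^2,\qquad
W_b(\varphi,\psi)=\re\big(\overline{\pa\varphi\psi}\,\pa\varphi{Z_b\psi}\big).
\end{gather*}
The functions of two arguments are symmetric.

\begin{Le}\label{basic}
Let $\varphi,\psi\in\cC$ and $q(\lambda)=\pa\varphi{e^{\lambda S}\psi}$.
\begin{enumerate}
\item We have $q(\lambda)=\varphi(+)\psi(+)\prod_{j=1}^N(e^\lambda+\alpha_je^{-\lambda})$ with $|\alpha_j|\le1$. The function $|q|$ is non-decreasing on $[0,\infty)$, and $|q'|\le2N^2|q(1/N)|$ on $[0,1/N]$.
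\item For $|\beta|\le1$, $\varphi-\beta\Theta\varphi\in\cC\cup\{0\}$. Moreover $D(\varphi,\psi)\ge0$, and for $|z|<1$
\begin{equation}\label{pick}
\frac{1-|z|}{1+|z|}\,p(\varphi)\le p(\varphi,R_z\psi)\le\frac{1+|z|}{1-|z|}\,p(\varphi).
\end{equation}
\item We have $W_b(\varphi,\psi)\ge0$. If $\psi\in R_\rho\cC$ with $0\le\rho<1$, then
\begin{equation}\label{strict}
|\pa\varphi{Z_b\psi}|\le\frac{1+\rho}{1-\rho}|\pa\varphi\psi|,\qquad
W_b(\varphi,\psi)\ge\frac{1-\rho}{1+\rho}|\pa\varphi\psi|^2>0.
\end{equation}
\item We have
\begin{equation}\label{sumW}
\tfrac14p(\psi)|\pa\varphi\psi|^2\le\sum_bW_b(\varphi,\psi)\le N^3\big(p(\varphi)+p(\psi)\big)|\pa\varphi{R\psi}|^2.
\end{equation}
\end{enumerate}
\end{Le}

For the operator $R$, the constant in \eqref{pick} and \eqref{strict} is $\coth(1/N)\le2N$.

\begin{proof}
(1) The factorization follows from (A). The modulus of each factor is non-decreasing for $\lambda\ge0$, and is at least $2/N$ at $\lambda=1/N$. So if $q_j$ denotes $q$ without its $j$-th factor, then $|q_j|\le\frac N2|q(1/N)|$ on $[0,1/N]$. This gives the bound on $q'$.

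(2) The polynomials of $\varphi$ and $\Theta\varphi$ have the same modulus on the unit torus. Apply the maximum principle to their quotient, first for $R_\rho\varphi$ and then letting $\rho\uparrow1$. The quotient is bounded by one in the polydisc, so $\varphi-\beta\Theta\varphi\in\cC$ for $|\beta|<1$. The case $|\beta|=1$ follows by closure. By (1), $f(z)=\pa{\Theta\varphi}{R_z\psi}/\pa\varphi{R_z\psi}$ is then bounded by one in the unit disc. Since $p(\varphi,R_z\psi)=1-|f(z)|^2$, \eqref{pick} follows from the Schwarz--Pick lemma.

(3) Split $\pa\varphi\psi=A_++A_-$ according to the value of $\sigma_b$. Then $\pa\varphi{Z_b\psi}=A_+-A_-$ and $W_b=|A_+|^2-|A_-|^2$. By (A), $|A_-|\le\rho|A_+|$. The case $\rho=1$ follows by continuity.

(4) We have $\sum_bW_b=\re(\overline{q(0)}q'(0))=\sum_j(1-|\alpha_j|^2)|q_j(0)|^2$. Use $\prod_j|\alpha_j|^2=(1-p(\varphi))(1-p(\psi))$ and $\frac12|q(0)|\le|q_j(0)|\le N|q(1/N)|$.
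\end{proof}

\subsection{Slabs}
Let $h:[\tau_0,\tau_1]\to\C$ be continuous. The \emph{slab} with field $h$ and thickness $\ell=\tau_1-\tau_0$ is the operator $T=T(\tau_0)$, where
\[
\partial_\tau T(\tau)=H(h(\tau))T(\tau),\qquad T(\tau_1)=I.
\]
For a constant field, $T=e^{-\ell H(h)}$. The transpose $T^t$ is the slab with the time order reversed. A slab is \emph{imaginary}, with \emph{profile} $\theta$, if $h=-i\theta$ with $\theta$ real. Such a slab commutes with $\Theta$, so
\begin{equation}\label{cons}
D(\varphi,T\psi)=D(T^t\varphi,\psi).
\end{equation}
For an imaginary slab we set $p(T)=p(T\up)=p(T^t\up)$.

\begin{Le}\label{slab}
Let $T$ be a slab of thickness $\ell$ with $\re h\ge\eta\ge0$.
\begin{enumerate}
\item If $\rho'=g(1-\rho^2)-2\eta\rho$ and $\rho(0)\in[0,1]$, then $TR_{\rho(0)}\cC\subset R_{\rho(\ell)}\cC$.
\item For $\varphi,\psi\in\cC$,
\begin{equation}\label{harnack}
e^{-2g\ell}\,W_b(T^t\varphi,\psi)\le W_b(\varphi,T\psi)\le e^{2g\ell}\,W_b(T^t\varphi,\psi).
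\end{equation}
\end{enumerate}
\end{Le}

\begin{proof}
(1) Consider a Trotter step of length $a$. The function $e^{aJ\sigma_x\sigma_{x'}}$ is in $\cC$, so multiplication by it preserves $R_\rho\cC$ by (A). The field multiplies $\rho$ by at most $e^{-2a\eta}$. The transverse field acts on each variable by a M\"obius map, and replaces $\rho$ by $(\rho+\tanh ag)/(1+\rho\tanh ag)$. Let $a\to0$ and use Hurwitz's theorem.

(2) Move the insertion of $Z_b$ through the slab. At a given time, call $\varphi,\psi$ the vectors on its two sides. Let $w_{ss'}$ be the pairing, over the sites other than $b$, of their restrictions to $\sigma_b=s$ and $\sigma_b=s'$. The number $\pa\varphi\psi=w_{++}+w_{--}$ is constant, and
\[
\partial_\tau\pa\varphi{Z_b\psi}=\pa\varphi{[Z_b,H]\psi}=-2g(w_{+-}-w_{-+}).
\]
Put $z_b=-\zeta$ in the polynomial of $\varphi$ and $z_b=\zeta$ in that of $\psi$. By (A) and Hurwitz's theorem,
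\[
w_{++}+(w_{+-}-w_{-+})\zeta-w_{--}\zeta^2=w_{++}(1+\alpha\zeta)(1+\beta\zeta),\qquad|\alpha|,|\beta|\le1.
\]
Hence $W_b=|w_{++}|^2(1-|\alpha\beta|^2)$ and
\[
\partial_\tau W_b=-2g|w_{++}|^2\big[(1-|\beta|^2)\re\alpha+(1-|\alpha|^2)\re\beta\big].
\]
The bracket has modulus at most $(|\alpha|+|\beta|)(1-|\alpha\beta|)\le1-|\alpha\beta|^2$. Thus $|\partial_\tau W_b|\le2gW_b$.
\end{proof}

We note three consequences. If $\ell\ge1$ and $0<\eta\le1$, then
\begin{equation}\label{gain}
T\cC\subset R_{1-c\eta}\cC.
\end{equation}
For an imaginary slab, $T\up\in R_{\tanh g\ell}\cC$, so that
\begin{equation}\label{crude}
p(T)\ge e^{-2g\ell}.
\end{equation}
Finally, $p(TR_z\psi)=p(T^t\up,R_z\psi)$ for an imaginary slab. Thus \eqref{pick} also compares $p(TR_z\psi)$ with $p(T)$.

\subsection{Decomposition Lemma}
Take a classical Ising ferromagnet on a finite set containing $\Lambda$, with fields of non-negative real part. Summing its Boltzmann weight over the spins outside $\Lambda$ gives a vector. Let $\cI$ be the set of non-zero limits of complex multiples of such vectors. By (LY), $\cI\subset\cC$. The set $\cI$ contains $\up$ and $\one$. It is invariant under complex conjugation, under $e^{\lambda S}$ for $\lambda\ge0$, and under slabs with $\re h\ge0$.

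\begin{Le}\label{decomp}
Let $\varphi\in\cI$. There are finitely many sites $b_i$ and vectors $\chi_i=\Theta\chi_i\in\cC$ such that
\begin{equation}\label{backbone}
D(\varphi,\xi)=\sum_iW_{b_i}(\chi_i,\xi)\qquad\text{for every vector }\xi.
\end{equation}
They can be chosen so that $B(\xi)=\sum_i|\pa{\chi_i}\xi|^2$ satisfies, for $\xi\in\cC$,
\begin{equation}\label{Bform}
D(\varphi,\xi)\le B(\xi),\qquad
B(R\xi)\le2N\,D(\varphi,R\xi)\le4N^2p(\varphi)|\pa\varphi{R\xi}|^2.
\end{equation}
\end{Le}

\begin{proof}
Let $\mathcal K$ be the convex cone of Hermitian forms in $\xi$ of the type on the right of \eqref{backbone}. Its generators with $\|\chi\|=1$ form a compact set, and they take the value $|\chi(+)|^2>0$ at $\xi=\up$. So $\mathcal K$ is closed, and we may assume that $\varphi$ comes from a finite model.

Consider any ferromagnet on a finite set containing $\Lambda$, with purely imaginary fields and weight $w$. For a vertex $a$, put $t_a=(\sigma_a+\sigma'_a)/2$ and
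\[
\mathcal W_a(\xi)=\sum_{\sigma,\sigma'}t_a\,w(\sigma)\xi(\sigma|_\Lambda)\,\overline{w(\sigma')\xi(\sigma'|_\Lambda)}.
\]
We show that $\mathcal W_a\in\mathcal K$ by induction on the number of edges. If $a\in\Lambda$, then $\mathcal W_a=W_a(\chi,\cdot)$, where $\chi=\Theta\chi\in\cC\cup\{0\}$ is the vector of the model. If $a\notin\Lambda$ is isolated, then $\mathcal W_a=0$. Otherwise take an edge $\{a,b\}$, and let $u\ge0$ be the hyperbolic tangent of its coupling. We have
\[
t_a(1+u\sigma_a\sigma_b)(1+u\sigma'_a\sigma'_b)=t_a(1+u^2\sigma_b\sigma'_b)+u\,t_b(1+\sigma_a\sigma'_a).
\]
Moreover, for real $s$,
\[
1+s^2\sigma\sigma'=\tfrac12\sum_\pm(1\pm is\sigma)\overline{(1\pm is\sigma')},
\]
and $1\pm is\sigma$ is a positive multiple of the weight of an imaginary field. So $\mathcal W_a$ is a non-negative combination of forms $\mathcal W_a$ and $\mathcal W_b$ of models without this edge. This completes the induction.

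Now replace the real parts of the fields defining $\varphi$ by couplings to a new vertex $o$. Fixing $\sigma_o=+1$ gives $\varphi$, and fixing $\sigma_o=-1$ gives $\Theta\varphi$. Hence $D(\varphi,\cdot)=\mathcal W_o\in\mathcal K$.

Finally, replace each $\chi_i$ by the two vectors $\chi_i/\sqrt2$ and $iZ_{b_i}\chi_i/\sqrt2$. This preserves \eqref{backbone} and makes $\sum_i|\pa{\chi_i}{Z_{b_i}\xi}|^2$ equal to $B(\xi)$. The Cauchy--Schwarz inequality gives $D\le B$. The other two inequalities follow from \eqref{strict} and \eqref{pick}.
\end{proof}

\section{Complex time analysis}\label{s:time}

\subsection{Dissipativity}
The solution $\psi(t)$ of Lemma \ref{scatt} is entire. For $\tau_0<\tau_1$ we have $\psi(t+i\tau_0)=T\psi(t+i\tau_1)$, where $T$ is the slab with field $-vt-iv\tau$. The real part of this field is non-negative if $\re t\le0$.

\begin{Pro}\label{wick}
For $\re t\le0$, $\psi(t)$ belongs to $\cI$.
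\end{Pro}

\begin{proof}
In this proof the constants depend on $L$ and $v$. Let $\psi_r$ be the solution with $\psi_r(-r+ir)=\up$. From this point, go straight down or straight to the right. On both paths the equation, in arc length, reads $\dot\psi_r=(A+\omega S)\psi_r$ with $\|A\|\le C$ and $\re\omega=vr$. Let $\kappa$ be the norm of the component orthogonal to $\up$, divided by $|\psi_r(+)|$. Then $\dot\kappa\le C(1+\kappa)^2-2vr\kappa$, so $\kappa\le C/r$ along both paths when $r$ is large.

In particular, the lines spanned by $\psi_r(-r)$ and by $\psi(-r)$ both tend to $\C\up$. The real time evolution is unitary, so suitable multiples of $\psi_r$ converge to $\psi$.

Let $\re t\le0$. The horizontal path gives $\psi_r(\re t+ir)=R_{\rho_r}\xi_r$, with $\xi_r\in\cC$ and $\rho_r\to0$. Thus $\psi_r(t)=T_rR_{\rho_r}\xi_r$, where $T_r$ is a slab with $\re h\ge0$. Divide $T_rR_z\xi_r$ by its value at $+$. The components of the result are holomorphic and bounded by one for $|z|<1$. By Schwarz's lemma, their values at $\rho_r$ and at $0$ differ by at most $2\rho_r$. The vector at $z=0$ is a multiple of $T_r\up\in\cI$.
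\end{proof}

Put $\varphi(t)=\overline{\psi(\bar t)}$. It solves the transposed equation with time reversed, so $\pa{\varphi(t)}{\psi(t)}=1$ for all complex $t$. It also lies in $\cI$ for $\re t\le0$. Both vectors are translation invariant, by uniqueness and because $\psi(0)$ does not vanish at $+$.

For real $t$, $\Theta\psi(-t)$ is the solution with all spins down at $t=+\infty$. So $P_L=|(\Theta\psi(0),\psi(0))|^2$, and \eqref{cons} gives
\begin{equation}\label{PD}
1-P_L=D(\varphi(i\tau),\psi(i\tau))\qquad\text{for all }\tau\in\R.
\end{equation}
The expectations of $Z_0$ in $\psi(0)$ and in $\Theta\psi(0)$ are $\pm M_L$. These two states are at trace norm distance $2\sqrt{1-P_L}$. Therefore
\begin{equation}\label{MP}
M_L^2\le1-P_L.
\end{equation}

\subsection{Non-resonant times}
The estimates of Section \ref{s:ly} involve insertions of $R$. We need times at which these cost a bounded factor. Fix $\tau_1\le\dots\le\tau_k$, with repetitions allowed. Write $1=\pa\varphi\psi$ as a matrix element of a product of slabs along the vertical line through $t$. Insert $R$ at each time $t+i\tau_j$, and call the result $K(t)$.

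\begin{Le}\label{nonres}
For $\re t\le0$ we have $|K(t)|\ge1$, and omitting insertions does not increase $|K(t)|$. For $0<\delta\le1$ there is $s\in[0,\delta]$ such that $|K(is/v)|\le e^{Ck/\delta}$.
\end{Le}

\begin{proof}
The first assertion is Lemma \ref{basic}(1), applied to one insertion at a time. As $K$ is entire, $\log|K|$ is a non-negative harmonic function on the closed left half-plane. At $t=-1/v$ the field has real part one. By \eqref{gain} and \eqref{strict}, the logarithmic derivative with respect to $\lambda$ of an insertion $e^{\lambda S}$ is then at most $CN$. So $\log|K(-1/v)|\le Ck$. The Poisson representation yields
\[
\int_\R\log|K(is/v)|\,\frac{ds}{\pi(1+s^2)}\le Ck. \qedhere
\]
\end{proof}

\subsection{The edge as a turning point}
Set $W(\tau)=W_0(\varphi(i\tau),\psi(i\tau))$. By \eqref{harnack},
\begin{equation}\label{Wlip}
W(0)=M_L,\qquad W(\tau)\ge e^{-2g|\tau-\tau'|}W(\tau').
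\end{equation}
The next Lemma says that $W$ ceases to be small at the Yang--Lee edge. It is proved in Section \ref{p:turn}.

\begin{Le}\label{turn}
For $\delta>0$ there is $c_\delta>0$ with the following property. For $v$ small and $L\ge v^{-3}$, there is $\tau$ with $|v\tau-y_c|\le\delta$ and $W(\tau)\ge c_\delta$.
\end{Le}

\section{Transmission through a succession of slabs}\label{s:prod}

\subsection{The upper bound}

\begin{Pro}\label{upper}
Let $\varphi\in\cI$, $\psi\in\cC$, and let $T_1,\dots,T_k$ be imaginary slabs. Then
\[
D(\varphi,T_1\cdots T_k\psi)\le(4N^5)^{k+1}\,p(\varphi)\,p(\psi)\prod_{j=1}^kp(T_j)\;
|\pa\varphi{RT_1R\cdots T_kR\psi}|^2.
\]
\end{Pro}

\begin{proof}
Let $\Phi\in\cI$ and $\xi\in\cC$, and apply Lemma \ref{decomp} to $\Phi$. Since $p(\chi_i)=0$, \eqref{sumW} and \eqref{Bform} give
\[
D(\Phi,\xi)\le N^3p(\xi)B(R\xi)\le2N^4p(\xi)\,D(\Phi,R\xi).
\]
By \eqref{cons} we may apply this at each of the $k+1$ cuts, from right to left. The first application gives the factor $p(\psi)$. The next ones give factors $p(T_jR\cdots)\le2Np(T_j)$. At the end use $p(\varphi,R\cdots)\le2Np(\varphi)$.
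\end{proof}

\subsection{The lower bound}
For a converse, we must exclude that two parts of the barrier transmit in different channels. We do this by placing between them a slab which is almost of rank one. For an imaginary slab $U$, define
\[
\Pi\xi=\frac{\pa\up{U\xi}}{\pa\up{U\up}}\,U\up.
\]

\begin{Le}\label{rank}
There are absolute constants $c_0,C$ such that, if $p(U)\le c_0N^{-5}$ and $\chi,\xi\in\cC$,
\[
\frac12\le\Big|\frac{\pa\chi{RUR\xi}}{\pa\chi{R\Pi R\xi}}\Big|\le2,\qquad
|\pa\chi{(U-\Pi)\xi}|\le CN^2p(U)^{1/5}|\pa\chi{R\Pi R\xi}|.
\]
\end{Le}

The proof is in Section \ref{p:rank}.

\begin{Pro}\label{lower}
Let $\Phi\in\cI$, and let $\psi\in\cC$ be translation invariant. Let $U$ be an imaginary slab of thickness $\ell$ with $p(U)\le c_0N^{-5}$. If $|\pa\Phi{RUR\psi}|\le K|\pa\Phi{U\psi}|$, then
\[
p(\Phi,U\psi)\ge e^{-2g\ell}\,p(\Phi)\,p(\psi)\Big(\frac{2^{-12}}{N^7K^2}-CN^6K^2p(U)^{1/5}\Big).
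\]
\end{Pro}

\begin{proof}
Normalize $|\pa\Phi{U\psi}|=1$. By Lemma \ref{basic}(1), $1\le|\pa\Phi{RU\psi}|\le K$. Apply Lemma \ref{decomp} to $\Phi$. By \eqref{harnack},
\begin{equation}\label{l0}
p(\Phi,U\psi)\ge e^{-2g\ell}\sum_iW_{b_i}(U^t\chi_i,\psi).
\end{equation}

i) We bound $B(U\psi)$ from below. For $0<\lambda\le1/N$, \eqref{pick}, \eqref{Bform} and Lemma \ref{basic}(1) give
\begin{align*}
\tfrac\lambda2p(\Phi)\le D(\Phi,e^{\lambda S}U\psi)\le B(e^{\lambda S}U\psi)
&\le2B(U\psi)+8N^4\lambda^2B(RU\psi)\\
&\le2B(U\psi)+32N^6K^2\lambda^2p(\Phi).
\end{align*}
The choice $\lambda=2^{-7}N^{-6}K^{-2}$ yields
\begin{equation}\label{l1}
B(U\psi)\ge2^{-10}N^{-6}K^{-2}p(\Phi).
\end{equation}

ii) Write $[\xi]=|\pa{U^t\up}{R\xi}|$. Then $|\pa\chi{R\Pi R\xi}|=w(\chi)[\xi]$, with $w(\chi)$ independent of $\xi$. Consider
\[
f(z)=\frac{\pa{R_zU^t\up}{\Theta\psi}}{\pa{R_zU^t\up}\psi}.
\]
It is bounded by one in the disc, and $1-|f(0)|^2=p(\psi)$. Multiply $\psi$ by a phase so that $f(0)\ge0$. Since $1-f$ has non-negative real part, $|1-f(e^{-2/N})|\le2Np(\psi)$.

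Decompose $\psi=\psi_1+i\psi_2$ with $\Theta\psi_j=\psi_j$. The vectors $\psi_j$ are translation invariant, and lie in $\cC\cup\{0\}$ by Lemma \ref{basic}(2). The bounds on $f$ and \eqref{strict} give
\begin{equation}\label{l2}
[\psi_1]\le[\psi],\qquad[\psi_2]\le Np(\psi)[\psi],\qquad[Z_b\psi_j]\le2N[\psi_j].
\end{equation}

iii) Let $\chi=\Theta\chi\in\cC$. The numbers $\pa\chi{U\psi_j}$ are real and the numbers $\pa\chi{UZ_b\psi_j}$ are imaginary. Hence
\[
W_b(U^t\chi,\psi)=i\pa\chi{U\psi_1}\pa\chi{UZ_b\psi_2}-i\pa\chi{U\psi_2}\pa\chi{UZ_b\psi_1}.
\]
We have $|\pa\chi{U\psi_j}|\le|\pa\chi{RUR\psi_j}|\le2w(\chi)[\psi_j]$. By translation invariance, $\Pi Z_b\psi_j$ does not depend on $b$. So Lemma \ref{rank} and \eqref{l2} give, for all $b,b'$,
\begin{align*}
|W_b(U^t\chi,\psi)-W_{b'}(U^t\chi,\psi)|
&\le CN^3p(U)^{1/5}w(\chi)^2[\psi_1][\psi_2]\\
&\le CN^4p(U)^{1/5}p(\psi)|\pa\chi{RUR\psi}|^2.
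\end{align*}
Averaging over $b'$ and using \eqref{sumW}, we get
\[
W_b(U^t\chi,\psi)\ge p(\psi)\Big(\frac{|\pa\chi{U\psi}|^2}{4N}-CN^4p(U)^{1/5}|\pa\chi{RUR\psi}|^2\Big).
\]
Insert this in \eqref{l0}. The claim follows from \eqref{l1} and from the bound $B(RUR\psi)\le4N^2K^2p(\Phi)$ given by \eqref{Bform}.
\end{proof}

\subsection{A single thick slab}
The link with the mass gap is proved in Section \ref{p:gap}.

\begin{Pro}\label{thick}
Fix $\kappa>0$ and $0\le y_1\le y_2<y_c$, and let $L=\lceil v^{-3}\rceil$. Let $T$ be an imaginary slab of thickness $\kappa/v$, whose profile has constant sign and satisfies $y_1\le|\theta|\le y_2$. Then, as $v\to0$ and uniformly in $\theta$,
\[
\kappa\Delta(y_2)-o(1)\le-v\log p(T)\le\kappa\Delta(y_1)+o(1).
\]
\end{Pro}

\section{Adiabatic transition asymptotics}\label{s:main}

\begin{Th}\label{main}
Let $d\ge1$, $g>0$ and $J\ge0$. Let $n(v)$ and $M(v)$ be the infinite volume density of excitations and remanent magnetization defined in Lemma \ref{scatt}. With $\gamma=\int_0^{y_c}\Delta(y)\,dy$, we have
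\[
\lim_{v\to0}v\log n(v)=-2\gamma,\qquad\lim_{v\to0}v\log M(v)=-\gamma.
\]
If $L=L(v)\ge v^{-3}$ and $v\log L\to0$, the total probability of leaving the ground state satisfies
\[
\lim_{v\to0}v\log(1-P_L(v))=-2\gamma.
\]
The rate $\gamma$ is finite. It is positive for all $J<J_c$, and zero for $J>J_c$.
\end{Th}

\noindent{\bf Remarks:}\\
i) For $J=0$ we have $y_c=g$ and $\Delta(y)=2\sqrt{g^2-y^2}$. Then $2\gamma=\pi g^2$, which is the Landau--Zener exponent.\\
ii) The rate is expressed through equilibrium quantities only. No assumption is made on the nature of the singularity at $iy_c$, or on the spectrum above the gap.\\
iii) The lower bound holds for all small $v$. In particular, interference between the many levels produces no exceptional sweep rates at which the transitions are exponentially smaller.\\
iv) The Theorem gives the exponent, not the prefactor. The proof uses both the sign of $J$ and the linearity of the sweep.\\
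v) The proof is completed in Section \ref{p:main}.

\section{Technicalities}\label{s:tech}

\subsection{Proof of Lemma \ref{scatt}}\label{p:scatt}
We work in the Heisenberg picture and set $k_x=-vt+J\sum_{x'\sim x}Z_{x'}$. Then $\dot Z_x=-2gY_x$ and $\dot X_x=2k_xY_x$. For $v|t|\ge4dJ+1$ it follows that
\[
\frac d{dt}\big(Z_x+gk_x^{-1}X_x\big)=-gk_x^{-1}\dot k_xk_x^{-1}X_x.
\]
The operator $\dot k_x$ is bounded. So $Z_x(t)$ has limits $Z_x(\pm\infty)$, and for $v\le1$
\begin{equation}\label{tail}
\|Z_x(t)-Z_x(\pm\infty)\|\le\frac C{v^2|t|}\qquad(\pm vt\ge4dJ+1).
\end{equation}
The joint spectral projections of the $Z_x(t)$ have rank one and converge. This gives the existence and uniqueness of $\psi$, and the existence of $P_L$ and $n_L$.

To prove \eqref{tl}, rotate each spin so that $gX_x-vtZ_x$ becomes $(g^2+v^2t^2)^{1/2}Z_x$. The Hamiltonian in this frame is
\[
-(g^2+v^2t^2)^{1/2}S-J\sum Z_xZ_{x'}+V(t),
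\]
where $V(t)$ is a sum of one-site and nearest neighbour terms of norm at most $C/(1+v|t|)$. The other terms commute with one another. Passing to their interaction picture therefore enlarges supports by one lattice step only.

We apply the Lieb--Robinson bound for time dependent finite range interactions \cite{NSY}. It shows that the evolution of $Z_0$ from $-t_*$ to $t_*$, or to $0$, is within
\[
CL^d\exp\big(Cv^{-1}\log(1+t_*)-cL\big)
\]
of an operator of norm at most one. This operator is supported in a cube of side $L/2$, and is the same for all tori of side $L'\ge L$. By \eqref{tail}, the restriction of the state $\psi(-t_*)$ to this cube is within $C(L^d/(v^2t_*))^{1/2}$ of the state with all spins up. Also by \eqref{tail}, replacing $+\infty$ by $t_*$ costs $C/(v^2t_*)$.

Choose $t_*=e^{c_1vL}$ with $c_1$ small. Since $vL\ge L^{2/3}$, we obtain $|n_L-n_{L'}|+|M_L-M_{L'}|\le e^{-cvL}$ for small $v$. \qed

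\subsection{Mixing in a strong real field}
For an integer $r\ge1$, consider the path measure on the cube $\{|x|_\infty\le r\}\times[-r,r]$. Let $\omega(x,\tau)$ be the difference of the means of $\sigma_x(\tau)$ under $+$ and $-$ boundary conditions. The following estimate is of a standard type.

\begin{Le}\label{mix}
There is $h_0\ge1$ such that, for $h\ge h_0$,
\[
\omega(x,\tau)\le C\exp\big(-g\min(r-|x|_\infty,r-|\tau|)\big).
\]
\end{Le}

\begin{proof}
Given the other paths, $\sigma_x$ feels a field at least $h-2dJ$. In either time direction it is a two-state Markov chain, whose two jump rates have product $g^2$, hence sum at least $2g$. So changing an end condition at distance $s$ changes its mean by at most $2e^{-2gs}$. For the same reason, the covariance of $\sigma_x(\tau)$ and $\sigma_x(\tau')$ is at most $e^{-2g|\tau-\tau'|}$ times the variance of $\sigma_x(\tau')$.

By FKG this variance is at most $4\pi_h(\tau')$. Here $\pi_h(\tau')$ is the probability of a minus sign for a single path with constant field $h-2dJ$ and minus end conditions. Couple the two measures on the cube monotonically, and interpolate between the two fields felt by $\sigma_x$. This gives
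\[
\omega(x,\tau)\le4e^{-2g(r-|\tau|)}+4J\sum_{x'\sim x}\int_{-r}^re^{-2g|\tau-\tau'|}\pi_h(\tau')\,\omega(x',\tau')\,d\tau',
\]
with $\omega=2$ outside the cube. As $h\to\infty$, $\pi_h$ tends to zero uniformly outside any fixed neighbourhood of the two ends. Thus $\int e^{-g|\tau-\tau'|}\pi_h(\tau')d\tau'\to0$, uniformly in $r$ and $\tau$. For large $h$ the integral operator therefore has norm at most $1/2$ in the weighted supremum norm of the statement.
\end{proof}

By FKG, the law in the cube under any other boundary condition lies between the two extreme ones. So one-point and two-point functions deep inside the cube depend exponentially little on what happens outside it.

\subsection{Proof of Lemma \ref{edge}}\label{p:edge}
By Lemma \ref{mix}, $|m_{L'}-m|\le Ce^{-cL}$ on $[h_0,h_0+1]$ for all $L'\ge L$. These functions have non-negative real part and are bounded by one at $h=1$. Hence they are $O(1/\eta)$ on bounded subsets of $\re h\ge\eta/2$. In a large half-disc of that half-plane, the harmonic measure of the segment $[h_0,h_0+1]$ is at least $c\eta$ at the points considered below. The two-constants theorem gives
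\begin{equation}\label{twoc}
|m_{L'}(h)-m(h)|\le C\eta^{-1}e^{-cL\eta}\qquad(\eta\le\re h\le\tfrac12,\ \ \im h\text{ bounded}).
\end{equation}

For an integer $k\ge2$, partial fractions give
\begin{equation}\label{test}
f(s)=\prod_{j=1}^k\frac{j^2\eta^2}{s^2+j^2\eta^2}=\eta\sum_{j=1}^kc_j\frac{j\eta}{s^2+j^2\eta^2},
\end{equation}
with $c_j$ depending only on $k$. Take $\eta=L^{-1/2}$, and let $\nu,\nu'$ be any two of the measures $\mu$ and $\mu_{L'}$, $L'\ge L$. By \eqref{herg} and \eqref{twoc}, their integrals against $f(\cdot-\xi)$ differ by $O(e^{-c\sqrt L})$ for bounded $\xi$. Now $f\le f(0)=1$, and
\[
f(s)\le CL^{-(k-1)/3}\frac{\eta^2}{s^2+\eta^2}\qquad\text{for }|s|\ge L^{-1/3}.
\]
Choosing $k$ large, we conclude that
\begin{equation}\label{atoms}
\nu(\{\xi\})\le\nu'\big([\xi-L^{-1/3},\xi+L^{-1/3}]\big)+CL^{-d-2}.
\end{equation}
Each atom of $\mu_L$ has mass at least $L^{-d-1}$. Taking $\nu=\mu_L$ and $\nu'=\mu$ proves (1).

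If $J>J_c$, then $e$ is not differentiable at $0$, so $y_c=0$.

Let $J<J_c$. We first recall why $e$ is $C^\infty$, following Lebowitz \cite{Le}. By (S) and the Griffiths and GHS inequalities, truncated two-point functions in boxes with free boundary conditions decay exponentially, uniformly in the box and in $h\in\R$. By FKG, the covariance of two products of spins is bounded by a constant times the sum of the covariances of their factors. Hence every cumulant decays exponentially in the diameter of its arguments. So each derivative of the free energy density is bounded uniformly in the box, and $e\in C^\infty(\R)$.

By \eqref{test}, $\int f\,d\mu=-\eta\sum_jc_je'(j\eta)$ for every $\eta>0$. The decay of $f$ at infinity forces $\sum_jc_jj^{2l+1}=0$ for $0\le l\le k-2$. Since $e'$ is odd and smooth, $\int f\,d\mu=O(\eta^{2k})$. Hence $\mu([-\eta,\eta])=O(\eta^\infty)$.

Let $y_L=\min(1,\operatorname{dist}(0,\operatorname{supp}\mu_L))$. By \eqref{atoms} with $\nu=\mu_L$ and $\nu'=\mu$, we get $y_L\ge L^{-1/4}$ for large $L$. With $\nu=\mu_{2L}$ and $\nu'=\mu_L$, we get $y_{2L}\ge y_L-L^{-1/3}$ for large $L$. Therefore, for a fixed large $L$,
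\[
y_{2^jL}\ge L^{-1/4}-CL^{-1/3}>0\qquad\text{for all }j.
\]
Vague convergence and \eqref{supp} give $y_c>0$. \qed

\subsection{Proof of Propositions \ref{gap} and \ref{thick}}\label{p:gap}
A slab $\mathbb T$ \emph{with free ends} has partition function $\pa\one{\mathbb T\one}$. Its correlations are defined by inserting operators $Z_x$. We write $G(a,b)$ for its truncated two-point function at space-time points $a,b$. We fix $y<y_c$ and take $L$ large; the constants depend on $y$. If $y_c=0$, only the continuation to $\re h>0$ in step ii) is needed.

\smallskip
i) \emph{Positivity and bounds.} Let the thickness be in $[2,L]$ and let $|h(\tau)|\le y$. By Lemma \ref{edge}, fine Trotter approximations of $\operatorname{Tr}e^{-LH(h)}$ have no zero in $|h|\le y$. So their cumulant series converge at $h=iy$. By (U) all terms have the same sign there, so the convergence is absolute.

The approximation of the slab is obtained from that of the trace by deleting bonds and sites. By (U) again, its cumulant series is dominated term by term. Its partition function, divided by the one in zero field, thus has modulus bounded below by the corresponding ratio for the trace at $h=iy$. This bound survives the Trotter limit, so $\pa\one{\mathbb T\one}\ne0$.

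For $h=-i\theta$, (U) also shows that the Taylor coefficients in $\theta$ of the approximations of $G(a,b)$ are non-negative. Consequently
\begin{equation}\label{mono}
G(a,b)\text{ is non-negative and non-decreasing in the profile, for }0\le\theta\le y.
\end{equation}

Suppose that $\re h$ is a non-zero constant. Each insertion has a slab of thickness at least one on one side of it. By \eqref{gain}, \eqref{strict} and the spin flip symmetry,
\[
|G(a,b)|\le C(1+|\re h|^{-2}).
\]
This bound does not require $|h|\le y$. Now let $|h(\tau)|\le y$, with constant real part which may vanish. Add to the field a constant running over a small circle of fixed radius, and use that $\log|G|$ is subharmonic. Since $\log|\re h|$ is integrable on the circle, we obtain
\begin{equation}\label{Gbd}
|G(a,b)|\le C.
\end{equation}

\smallskip
ii) \emph{Infinite volume.} Take the slab on $[-L/2,L/2]$ with free ends and constant field $h$. For $\ell\le L/8$, let $G^L_h(x,\ell)$ be its truncated function at $(0,-\ell/2)$ and $(x,\ell/2)$. For real $h\ge h_0$, Lemma \ref{mix} shows that $G_h$ exists, that
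\[
|G^L_h(x,\ell)|\le Ce^{-c(|x|+\ell)},
\]
and that $|G^L_h(x,\ell)-G_h(x,\ell)|\le Ce^{-cL}$ for $|x|_\infty\le L/8$.

By i), the functions $G^L_h$ are holomorphic and uniformly bounded near each compact subset of $\{\re h>0\}\cup\{|h|<y_c\}$, for large $L$. Vitali's theorem gives the continuation of $G_h$. The two-constants theorem carries both estimates to $h=\pm iy$, with a smaller $c$. Hence $a_y(\ell)=\sum_xG_{iy}(x,\ell)$ satisfies
\begin{equation}\label{aell}
0\le a_y(\ell)\le Ce^{-c\ell},\qquad
\Big|\sum_{x\in\Lambda}G^L_{\pm iy}(x,\ell)-a_y(\ell)\Big|\le Ce^{-cL}.
\end{equation}

\smallskip
iii) \emph{Comparison with $p$.} Let $\mathbb T=T'T_1T_2T''$ be an imaginary slab as in i); some factors may be the identity. Put $T=T_1T_2$. Let $\Gamma$ be the sum of $G(a,b)$ over $a$ in one face of $T$ and $b$ in the other. We claim that
\begin{equation}\label{Gp}
\tfrac14p(T)\le\Gamma\le CN^{17}p(T_1)p(T_2).
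\end{equation}
The vectors $\varphi=T'^t\one$ and $\psi=T''\one$ are in $\cI$ and are fixed by $\Theta$. Taylor's formula gives, as $\lambda\downarrow0$,
\[
p(e^{\lambda S}\varphi,Te^{\lambda S}\psi)
=1-\Big|\frac{\pa\varphi{e^{-\lambda S}Te^{\lambda S}\psi}}{\pa\varphi{e^{\lambda S}Te^{\lambda S}\psi}}\Big|^2
=4\Gamma\lambda^2+O(\lambda^3).
\]
By \eqref{pick}, applied twice, the left side is at least $p(T)\tanh^2\lambda$. This proves the first inequality in \eqref{Gp}.

For the second, apply Proposition \ref{upper}, noting that $p(e^{\lambda S}\varphi)$ and $p(e^{\lambda S}\psi)$ are at most $4N\lambda$. Letting $\lambda\downarrow0$, it remains to bound $|q(1/N)/q(0)|$, where
\[
q(\lambda)=\pa\varphi{e^{\lambda S}T_1e^{\lambda S}T_2e^{\lambda S}\psi}.
\]
As in Lemma \ref{basic}(1), $q$ is a multiple of $\prod_{j=1}^{3N}(e^\lambda+\alpha_je^{-\lambda})$ with $|\alpha_j|\le1$. The symmetry $q(-\bar\lambda)=\overline{q(\lambda)}$ forces $|\alpha_j|=1$. Hence
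\[
\log\Big|\frac{q(1/N)}{q(0)}\Big|^2\le\sum_j\frac{4\sinh^2(1/N)}{|1+\alpha_j|^2}=\sinh^2(1/N)\,(\log q)''(0).
\]
The number $(\log q)''(0)$ is a sum of $9N^2$ values of $G$. So the right side is bounded by \eqref{Gbd}, and \eqref{Gp} follows.

\smallskip
iv) \emph{Conclusion.} Let $1\le\ell\le\sqrt L$. Apply \eqref{Gp} to the slab of ii), with $T=e^{-\ell H(-iy)}$. By \eqref{crude}, the error in \eqref{aell} is negligible compared with $\Gamma/N$. Thus
\begin{equation}\label{ap}
N^{-C}a_y(\ell)\le p(e^{-\ell H(-iy)})\le N^Ca_y(\ell).
\end{equation}
Taking two non-trivial factors in \eqref{Gp}, and $L$ of order $(\ell_1+\ell_2)^2$, gives
\[
a_y(\ell_1+\ell_2)\le C(\ell_1+\ell_2)^C\,a_y(\ell_1)\,a_y(\ell_2),\qquad\ell_1,\ell_2\ge1.
\]
A sequence which is subadditive up to a logarithmic error has a limiting slope \cite{dBE}. So \eqref{delta} exists along the integers. The same inequality with $\ell_2\in[1,2]$ extends this to real $\ell$. We get $\Delta>0$ from \eqref{aell}, $\Delta\le2g$ from \eqref{crude} and \eqref{ap}, and monotonicity from \eqref{mono}. This proves Proposition \ref{gap}.

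In Proposition \ref{thick} we may assume $\theta\ge0$, by complex conjugation. Apply \eqref{Gp} with $\mathbb T=T$, and use \eqref{mono}. Up to powers of $N$, $p(T)$ lies between its values for the constant profiles $y_1$ and $y_2$. These are given by \eqref{ap} and \eqref{delta}, and $v\log N\to0$. \qed

\subsection{Proof of Lemma \ref{turn}}\label{p:turn}
Let $F(h)=\pa{\varphi(-h/v)}{Z_0\psi(-h/v)}$. This function is entire. By Proposition \ref{wick} and Lemma \ref{basic}(3), its real part is non-negative for $\re h\ge0$. The measure which represents it on the imaginary axis, as in \eqref{herg}, is $\pi^{-1}W(-\xi/v)\,d\xi$.

We show that $F(h)\to m(h)$ for real $h\ge h_0$, as $v\to0$ with $L\ge v^{-3}$. The measures then converge vaguely to $\mu$. Since $-y_c\in\operatorname{supp}\mu$, the Lemma follows.

Fix an integer $k\ge1$. Then $F(h)$ is the magnetization in the middle of the slab with field $h-iv\tau$ on $[-k,k]$, with certain boundary vectors in $\cC$. Write one half of the slab as a product $T_1\cdots T_k$ of unit slabs. By \eqref{gain}, $T_j\cC\subset R_\rho\cC$ for a fixed $\rho\in(0,1)$. For $\chi,\xi\in\cC$ and $|w|<1$, set
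\[
E(w)=(R_{w/\rho}T_1)\cdots(R_{w/\rho}T_k),\qquad
f_\xi(w)=\frac{\pa\chi{Z_0E(w)\xi}}{\pa\chi{E(w)\xi}}.
\]
As $E(w)\cC\subset R_w\cC$, the function $f_\xi$ is holomorphic, and bounded by $(1+|w|)/(1-|w|)$.

The numerator of $f_\xi-f_{\xi'}$ is a matrix element of the second exterior power of $E(w)$. Since $R_0$ has rank one, it vanishes to order $k$ at $w=0$. By Schwarz's lemma in the disc of radius $(1+\rho)/2$,
\[
|f_\xi(\rho)-f_{\xi'}(\rho)|\le Ce^{-ck}.
\]
So we can replace both boundary vectors by $\one$, at a cost $Ce^{-ck}$.

With free ends and field $h-i\zeta\tau$, the magnetization is holomorphic and bounded for complex $|\zeta|\le1/(2k)$. Replacing $\zeta=v$ by $\zeta=0$ thus costs $Ckv$. By Lemma \ref{mix}, the resulting magnetization is $m(h)+O(e^{-ck})$ once $L$ is large. Let $v\to0$, then $k\to\infty$. \qed

\subsection{Proof of Lemma \ref{rank}}\label{p:rank}
Let $\eta=p(U)^{1/5}$, so that $2\eta\le1/N$ if $c_0$ is small. Put
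\[
A(z,w)=\pa{R_z\chi}{UR_w\xi},\qquad A^*(z,w)=\pa{\Theta R_z\chi}{UR_w\xi}.
\]
For $|z|,|w|\le1-\eta$, two applications of \eqref{pick} give $0\le1-|A^*/A|^2\le4\eta^3$. So $A^*$ does not vanish there, and $u=\log|A/A^*|$ is $O(\eta^3)$.

The function $A$ is holomorphic in both variables, whereas $A^*$ is holomorphic in $w$ and antiholomorphic in $z$. Hence $u$ is harmonic in each variable, and
\[
\partial_z\partial_w\log A=2\partial_z\partial_wu.
\]
By the gradient estimate for harmonic functions, this is $O(\eta)$ for $|z|,|w|\le1-2\eta$. Integrating from $0$ in each variable gives
\[
A(z,w)=(1+O(\eta))\frac{A(z,0)A(0,w)}{A(0,0)}=(1+O(\eta))\pa{R_z\chi}{\Pi R_w\xi}.
\]
In particular, for $\lambda\ge2\eta$,
\[
\pa\chi{e^{\lambda S}Ue^{\lambda S}\xi}=(1+O(\eta))\pa\chi{e^{\lambda S}\Pi e^{\lambda S}\xi}.
\]
The choice $\lambda=1/N$ proves the first assertion. For the second, take $\lambda=2\eta$ and remove the two exponentials on each side by Lemma \ref{basic}(1). This is allowed because $U$, $\Pi$ and their transposes preserve $\cC$. The total error is at most $CN^2\eta\,|\pa\chi{R\Pi R\xi}|$. \qed

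\subsection{Proof of Theorem \ref{main}}\label{p:main}
The assertions on $\gamma$ follow from Lemma \ref{edge} and Proposition \ref{gap}. By \eqref{tl}, \eqref{union} and \eqref{MP}, it is enough to prove, for $L=\lceil v^{-3}\rceil$, that
\begin{equation}\label{goal}
\limsup_{v\to0}v\log(1-P_L)\le-2\gamma,\qquad\liminf_{v\to0}v\log M_L\ge-\gamma.
\end{equation}
If $y_c=0$, the first bound is trivial, and the second follows from Lemma \ref{turn} and \eqref{Wlip}. So assume $y_c>0$.

\smallskip
i) \emph{Choice of the cuts.} Fix a small $\delta>0$, and let $k_0$ be the integer with $y_c-3\delta<k_0\delta\le y_c-2\delta$. For $|k|\le k_0$ and $s\in[0,\delta]$ put
\[
\tau_k=\frac{s+k\delta}v,\qquad\tau_k'=\tau_k-\frac{\delta^2}v.
\]
By Lemma \ref{nonres}, we can choose $s=s(v)$ so that inserting $R$ at most twice at each of these times multiplies $\pa\varphi\psi=1$ by a factor of modulus between $1$ and $K$. Here $K$ depends on $\delta$ but not on $v$.

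Write $\varphi_k=\varphi(i\tau_k)$ and $\psi_k=\psi(i\tau_k)$. Let $T_k$ be the slab with profile $v\tau$ on $[\tau_k,\tau_{k+1}]$, so that $\psi_k=T_k\psi_{k+1}$. Its profile lies in $[k\delta,(k+2)\delta]$. Below, $C$ is independent of $\delta$, and $o(1)$ refers to $v\to0$ at fixed $\delta$.

\smallskip
ii) \emph{Upper bound.} Apply Proposition \ref{thick} to each $T_k$ with $k\ne-1$, and use $p(T_{-1})\le1$. As $\Delta$ is monotone and at most $2g$,
\[
-v\sum_{k=-k_0}^{k_0-1}\log p(T_k)\ge2\delta\sum_{j=2}^{k_0}\Delta(j\delta)-o(1)\ge2\gamma-C\delta-o(1).
\]
Apply Proposition \ref{upper} to $\varphi_{-k_0}$, to these slabs, and to either $\psi_{k_0}$ or $R\psi_{k_0}$. With \eqref{cons} and \eqref{PD} we obtain
\begin{equation}\label{up}
(1-P_L)+D(\varphi_{k_0},R\psi_{k_0})\le e^{-(2\gamma-C\delta-o(1))/v}.
\end{equation}
Letting $\delta\to0$ proves the first half of \eqref{goal}.

\smallskip
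iii) \emph{Lower bound at the edge.} By Lemma \ref{turn} and \eqref{Wlip}, $W(\tau_{k_0})\ge c_\delta e^{-8g\delta/v}$. On the other hand, \eqref{sumW} gives
\[
W(\tau_{k_0})\le N^2K^2\big(p(\varphi_{k_0})+p(\psi_{k_0})\big).
\]
By \eqref{pick}, $p(\varphi_{k_0})\le2N\,D(\varphi_{k_0},R\psi_{k_0})$. Since $\gamma>0$, \eqref{up} shows that this term is negligible if $\delta$ is small. Hence
\begin{equation}\label{start}
p(\psi_{k_0})\ge e^{-(8g\delta+o(1))/v}.
\end{equation}

\smallskip
iv) \emph{Propagation to the real axis.} For $0\le k<k_0$, split $T_k=T'_kU_k$ at the time $\tau'_{k+1}$. By Proposition \ref{thick},
\[
p(T'_k)\ge e^{-(\delta\Delta(k\delta)+o(1))/v},\qquad
p(U_k)\le e^{-(\delta^2\Delta(y_c-\delta)-o(1))/v}.
\]
In particular $p(U_k)$ is smaller than any power of $1/N$.

Let $\Phi=(T'_k)^tR\varphi_k\in\cI$. By \eqref{pick} and \eqref{cons},
\[
p(\Phi)\ge\frac{p(T'_k)}{2N},\qquad
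p(\psi_k)\ge\frac{p(R\varphi_k,\psi_k)}{2N}=\frac{p(\Phi,U_k\psi_{k+1})}{2N}.
\]
By i), $|\pa\Phi{U_k\psi_{k+1}}|\ge1$ and $|\pa\Phi{RU_kR\psi_{k+1}}|\le K$. So Proposition \ref{lower} applies, and gives
\[
p(\psi_k)\ge e^{-(\delta\Delta(k\delta)+2g\delta^2+o(1))/v}\,p(\psi_{k+1}).
\]
We have $k_0\delta\le y_c$ and $\delta\sum_{k=0}^{k_0-1}\Delta(k\delta)\le\gamma+2g\delta$. Iterating from \eqref{start} therefore yields
\[
p(\psi_0)\ge e^{-(\gamma+C\delta+o(1))/v}.
\]
Finally, $0\le\tau_0\le\delta/v$. By \eqref{Wlip}, \eqref{sumW} and translation invariance,
\[
M_L\ge e^{-2g\delta/v}\,W(\tau_0)\ge e^{-2g\delta/v}\,\frac{p(\psi_0)}{4N}.
\]
Letting $v\to0$ and then $\delta\to0$ proves the second half of \eqref{goal}. \qed

\end{document}
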